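# The closing lemma and the duality condition for CAT(0) groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Closing Lemma of Ballmann and Buyalo for all geometric actions: a group acting geometrically on a CAT(0) space with a rank one geodesic contains a rank one isometry. For geodesically complete spaces we prove that every geometric action satisfies the duality condition, which answers a question of Ballmann. We also show that the action on the boundary is then minimal unless the space is a line, a product, or a symmetric space or Euclidean building of higher rank. The main new tool is that antipodality between top-dimensional spheres at infinity is preserved by the heat flow.

## 1. Introduction

Lytchak [Ly26], extending [FL08], has proved that every proper metric space has a unique de Rham decomposition. In nonpositive curvature the main remaining problem is to describe the irreducible factors. This is the rank rigidity problem.

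Let $X$ be a proper noncompact CAT(0) space, with visual boundary $\partial X$ and Tits boundary $\partial_TX$. An isometric action is *geometric* if it is properly discontinuous and cocompact. A geodesic line has *rank one* if it bounds no flat half-plane. Such a line exists exactly when $\operatorname{diam}\partial_TX>\pi$. An isometry has rank one if it has a rank one axis.

Let $\Gamma$ act geometrically on $X$. Ballmann and Buyalo [BBu08] divided the Rank Rigidity Conjecture into two parts. (They state them more generally for actions with full limit set.)

* **Closing Lemma.** If $\operatorname{diam}\partial_TX>\pi$, then $\Gamma$ contains a rank one isometry.
* **Diameter Rigidity.** If $X$ is geodesically complete and $\operatorname{diam}\partial_TX=\pi$, then $X$ is a nontrivial product, a symmetric space or a Euclidean building.

Fix $o\in X$. Points $\xi,\eta\in\partial X$ are *dual* if $g_j^{-1}o\to\xi$ and $g_jo\to\eta$ for some $g_j\in\Gamma$. The *duality condition* requires the endpoints of every line to be dual. For manifolds it follows from the invariance of the Liouville measure, and the proofs of rank rigidity start from it. Ballmann asked whether it holds for singular geodesically complete spaces [Ba95, Question 1.6]; see also [St3, §2].

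**Previous results.** Rank rigidity is known for manifolds [Ba85, BS87], for 2-dimensional complexes [BBr95] and for cube complexes [CS11]. Stadler proved it for spaces without 3-flats [St1], after partial results of Ricks [Ri19]. Further cases of Diameter Rigidity are in [BBr00, St2].

For general spaces, a rank one isometry was known to exist if the Tits diameter exceeds $2\pi$ [BBu08]. This bound was lowered to $3\pi/2$ in [PS09], and to $2\pi-\arccos(-1/n)$ in [GS13], where $n$ is the maximal dimension of a flat. Stadler [St3] obtained rigidity theorems under the assumption of the duality condition.

**New results.**

**Theorem A (Closing Lemma).** *Let $\Gamma$ act geometrically on a proper CAT(0) space $X$. If $\operatorname{diam}\partial_TX>\pi$, then $\Gamma$ contains a rank one isometry.*

Geodesic completeness is not assumed here.

**Theorem B.** *Let $\Gamma$ act geometrically on a proper geodesically complete CAT(0) space $X$. Then $\Gamma$ acts minimally on $\partial X$, unless $X$ is $\mathbb R$, a nontrivial product, or a symmetric space or Euclidean building of rank at least two.*

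**Theorem C.** *Every geometric action on a proper geodesically complete CAT(0) space satisfies the duality condition.*

All three follow from a dichotomy in which the group need not be discrete.

**Theorem D.** *Let $\Gamma$ act cocompactly by isometries on a proper noncompact CAT(0) space $X$, with no fixed point in $\partial X$. Then one of the following holds.*

1. *$\Gamma$ acts minimally on $\partial X$.*
2. *$\operatorname{diam}\partial_TX=\pi$, and there is a nonempty proper closed invariant subset of $\partial X$ that contains all antipodes of its points.*

Theorems B and C also use the following result of Stadler. Theorems A and D do not.

**Theorem S** [St3, Theorem A]. *Let $X$ be a proper, geodesically complete, cocompact CAT(0) space. Suppose that a nonempty proper closed subset of $\partial X$ contains both or neither of the endpoints of each line. Then $X$ is a symmetric space, a Euclidean building or a nontrivial product.*

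Theorem C removes the duality hypothesis from the theorems of [St3] for geometric actions. In particular, by [St3, Theorem C], **the full Rank Rigidity Conjecture holds whenever $\partial_TX$ has a nonempty relatively compact open subset**. This includes every $X$ containing a periodic flat that bounds no flat half-space. We do not prove Diameter Rigidity in general. The case left open is a minimal boundary action with a nowhere locally compact Tits boundary of diameter $\pi$.

**Method.** Inclusion of orbit closures defines a preorder on the boundary sphere of a suitable maximal flat (§3). A dimension argument shows that the heat flow preserves its increasing functions (§4). Its equivalence classes are therefore smooth equidistant submanifolds (§5). If alternative 2 fails, we find a class that is both minimal and maximal. This uses a linking argument when the classes have positive dimension (§7), and a maximal parallel set when they are finite (§8).

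Limit maps and traces of invariant sets on spheres come from [GS13, Ri19]. The idea that branching produces reflections comes from [Ly05, St3], and minimal convex sets are used as in [Le00, CM09]. The argument of §4 is in the spirit of mirror coupling [Ke86].

## 2. Preliminaries

Until §9, $X$ and $\Gamma$ are as in Theorem D. The boundary carries the cone topology unless we say otherwise. We write $\angle\le\pi$ for the Tits angle and call two points *antipodal* if their angle is $\pi$. An *invariant set* is a nonempty closed $\Gamma$-invariant subset of $\partial X$.

An *$m$-flat* is an isometric embedding $F:\mathbb R^m\to X$, and $\hat F:S^{m-1}\to\partial X$ is its boundary map. Let $n$ be the maximal dimension of a flat. Let $S=S^{n-1}$, with spherical metric $d$ and uniform probability measure. A line $\ell$ has endpoints $\ell^\pm$ and parallel set $P(\ell)$.

We use the following standard facts [BH99, KL97].

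* The angle $\angle$ is lower semicontinuous. The space $(\partial X,\angle)$ is complete and CAT(1), and its Euclidean cone $CX$ is CAT(0).
* The Busemann function $b_\zeta$ depends continuously on $\zeta$, up to constants. Its asymptotic slope along rays to $\xi$ is $-\cos\angle(\zeta,\xi)$.
* The parallel set of a flat $G$ splits off $G$ as a factor. Its boundary consists of the $\zeta$ with $\angle(\zeta,\hat G(x))+\angle(\zeta,\hat G(-x))=\pi$ for all $x$.
* In a CAT(1) space, the geodesics between two points at distance $\pi$ form a spherical suspension.

We also use four cited results.

**(K)** $\partial_TX$ has geometric dimension $n-1$. Hence its compact subsets have topological dimension at most $n-1$, and those of $CX$ have dimension at most $n$ [Kl99, Theorems A and C]. These bounds persist in ultrapowers [Ly05, Lemma 11.1].

**(L)** Every round $(n-1)$-sphere in $\partial_TX$ bounds an $n$-flat [Le00, Proposition 2.1].

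**(BL)** In an $m$-dimensional CAT(1) space, every point has an antipode in every round $m$-sphere [BL05, Lemma 3.1].

**(HW)** Let $K$ be a compact metric space of dimension at most $m$. Every continuous map from a closed subset of $K$ to $S^m$ extends to $K$. Every continuous map $K\to\mathbb R^{m+1}$ is a uniform limit of continuous maps omitting $0$ [HW41, Chapter VI].

For an $n$-flat $F$ and $\zeta\in\partial X$, put
$$O_F(\zeta)=\{x\in S:\angle(\zeta,\hat F(x))=\pi\}.$$

**Lemma 2.1.**

(a) *$O_F(\zeta)$ is nonempty and compact, and $\angle(\zeta,\hat F(x))=\pi-d(x,O_F(\zeta))$ for all $x\in S$.*

(b) *If $\zeta_j\to\zeta$, every point of $O_F(\zeta)$ is a limit of points of $O_F(\zeta_j)$.*

(c) *If $n\ge2$ and $x$ is isolated in $O_F(\zeta)$, then a line joins $\zeta$ to $\hat F(x)$.*

*Proof.* Suppose $0<\angle(\zeta,\hat F(x))<\pi$. By (BL) in the space of directions at $\hat F(x)$, the geodesic from $\zeta$ to $\hat F(x)$ extends inside $\hat F(S)$ to a geodesic of length $\pi$. With the triangle inequality this gives (a); the cases of angle $0$ and $\pi$ are clear. Part (b) follows from (a) and lower semicontinuity.

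In (c), part (a) shows that all points of $\hat F(S)$ near $\hat F(x)$ lie on geodesics from $\hat F(x)$ to $\zeta$. These geodesics form a round $(n-1)$-sphere, and (L) applies. ∎

The points dual to a given point form an invariant set. The next lemma is a case of $\pi$-convergence [PS09].

**Lemma 2.2.** *If $g_j^{-1}o\to\xi$, $g_jo\to\eta$, and $\zeta$ is antipodal to $\xi$, then $g_j\zeta\to\eta$.*

*Proof.* By convexity, $b_\zeta(g_j^{-1}o)-b_\zeta(o)$ is asymptotic to $d(o,g_jo)$. So the average slope of $b_{g_j\zeta}$ along $[o,g_jo]$ tends to $-1$. By convexity again, the Busemann function of any accumulation point of $g_j\zeta$ has slope $-1$ along the ray from $o$ to $\eta$. That point is therefore $\eta$. ∎

Let $\mathcal E$ be the closure of $\Gamma$ in $(\partial X)^{\partial X}$. It is a semigroup, and we call its elements *limit maps*. Limit maps are 1-Lipschitz for $\angle$ and preserve invariant sets. They do not increase any $\Gamma$-invariant lower semicontinuous function. Limits of sequences below are taken along a fixed nonprincipal ultrafilter.

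To *pull* an $n$-flat $F$ along $x\in S$, choose $g_j\in\Gamma$ with $g_jF(jx)$ bounded. Put $F'=\lim g_jF(\cdot+jx)$ and $\omega=\lim g_j$. By Lemma 2.2,
$$\omega\circ\hat F=\hat F',\qquad \omega\zeta=\hat F'(-x)\ \text{ for every antipode }\zeta\text{ of }\hat F(x).\tag{2.1}$$

## 3. A preorder on the sphere

A *minimal family* is a minimal nonempty closed set of $n$-flats invariant under $\Gamma$ and under translations of $\mathbb R^n$. By cocompactness and Zorn's lemma, the orbit closure of any $n$-flat contains one. Fix a minimal family $\mathcal F$ and $F\in\mathcal F$.

The *trace* of an invariant set $A$ is
$$A_{\mathcal F}=\{x\in S:\hat F(x)\in A\}.$$
By minimality it does not depend on the choice of $F\in\mathcal F$.

**Lemma 3.1.** *Let $A$ be an invariant set.*

(a) *$-O_F(\zeta)\subset A_{\mathcal F}$ for all $\zeta\in A$. In particular $A_{\mathcal F}\ne\emptyset$.*

(b) *$d(x,A_{\mathcal F})=\inf_{a\in A}\angle(a,\hat F(x))=\pi-\sup_{a\in A}\angle(a,\hat F(-x))$.*

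(c) *Every point of $\partial X$ lies in the orbit closure of a point of $\hat F(S)$.*

(d) *If some point of $A$ is antipodal to a point of a minimal invariant set $M$, then $-M_{\mathcal F}\subset A_{\mathcal F}$.*

*Proof.* Part (a) follows from (2.1). For $a\in A$, part (a) and Lemma 2.1 give
$$\angle(a,\hat F(x))\ge\pi-\angle(a,\hat F(-x))=d(x,-O_F(a))\ge d(x,A_{\mathcal F}).$$
Equality holds for a suitable $a\in\hat F(A_{\mathcal F})$, which proves (b).

By (a), any $\xi$ is dual to some $\hat F(-x)$. Then $\xi\in\overline{\Gamma\hat F(x)}$ by Lemma 2.2, which proves (c).

In (d), the function $\sup_{a\in A}\angle(a,\cdot)$ is invariant and lower semicontinuous. So it is constant on $M$, with value $\pi$. Now apply (b). ∎

Write $y\preceq x$ if $\hat F(y)\in\overline{\Gamma\hat F(x)}$. Equivalently, every trace containing $x$ contains $y$. By Lemma 3.1(b) and lower semicontinuity,
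$$y\preceq x\iff\sup_{g\in\Gamma}\angle(g\hat F(x),\hat F(-y))=\pi\iff -y\in\overline{\textstyle\bigcup_gO_F(g\hat F(x))}.\tag{3.1}$$
Thus $\preceq$ is a closed preorder, and
$$y\preceq x\iff -x\preceq -y.\tag{3.2}$$

A *class* is an equivalence class of the relation "$x\preceq y$ and $y\preceq x$". A *down-set* is a subset of $S$ that contains every point below any of its points. A continuous function $f$ is *increasing* if $y\preceq x$ implies $f(y)\le f(x)$.

The trace of a minimal invariant set is both a class and a down-set; we call it a *minimal class*. Every nonempty closed down-set $D$ contains a minimal class. Moreover $d(\cdot,D)$ is increasing. For traces this follows from Lemma 3.1(b), and every down-set is a union of traces.

Call $D$ *balanced* if it is a closed down-set with $D=-D$ and $\emptyset\neq D\ne S$.

**Proposition 3.2.** *If there is a balanced set, then alternative 2 of Theorem D holds.*

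*Proof.* The function $\phi=d(\cdot,D)$ is increasing and even. By (3.2), it takes equal values at comparable points. By Lemma 3.1(c), the trace of $\overline{\Gamma\xi}$ lies below a single point. So $\phi$ takes a single value $\Psi(\xi)$ on this trace.

The function $\Psi$ is invariant and satisfies $\Psi\circ\hat F=\phi$. Since $\Psi(\xi)$ is the value of $\phi$ on $O_F(\xi)$, Lemma 2.1(b) shows that $\Psi$ is continuous.

Let $\xi$ and $\zeta$ be antipodal, and choose $\hat F(y)$ dual to $\zeta$. By Lemma 2.2, $\hat F(y)\in\overline{\Gamma\xi}$ and $\zeta\in\overline{\Gamma\hat F(-y)}$. Hence $\Psi(\xi)=\Psi(\zeta)$. So $A=\Psi^{-1}(0)$ is a proper invariant set containing all antipodes of its points.

The function $\angle(\cdot,A)$ is invariant and lower semicontinuous, and it equals $\Psi$ on $\hat F(S)$. Every orbit closure contains a point of $\hat F(S)$ and lies in the orbit closure of such a point. Therefore $\angle(\cdot,A)=\Psi\le\pi/2$ everywhere.

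If $\xi\notin A$, there are thus points arbitrarily Tits-close to $\xi$ at which $\Psi$ is smaller. These are not antipodal to any antipode of $\xi$. So no point has Tits distance greater than $\pi$ from $\xi$. For $\xi\in A$, apply the same argument to the balanced set on which $\phi$ is maximal. ∎

## 4. Antipodes and the heat flow

**Lemma 4.1.** *Let $Y$ be a CAT(0) space whose compact subsets have dimension at most $n$. Let $G_1,G_2$ be $n$-flats in $Y$, and put $\Phi(u,v)=d(G_1u,G_2v)^2$. Suppose $f,h$ are $C^2$ and $f(u)+h(v)-\Phi(u,v)$ has a local minimum at $(u_0,v_0)$. Then*
$$\Delta f(u_0)+\Delta h(v_0)\ge 8n.$$

*Proof.* Assume $(u_0,v_0)=0$. Let $\Lambda$ be the affine function with value $\Phi(0)$ at $0$ and gradient $(\nabla f(0),\nabla h(0))$. Since $\Phi$ is convex, $\Phi\ge\Lambda$. Hence the eigenvalues $a_1\le\dots\le a_n$ of $\frac12D^2f(0)$ and $b_1\le\dots\le b_n$ of $\frac12D^2h(0)$ are nonnegative. It suffices to prove $a_j+b_{n+1-j}\ge4$ for each $j$.

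Suppose this fails for some $j$. Choose $a>a_j$ and $b>b_{n+1-j}$ with $a+b<4$. Put
$$t=\frac b{a+b},\qquad \kappa^2=\frac{ab}{a+b}<1,\qquad \|(u,v)\|^2=\frac{|u|^2}t+\frac{|v|^2}{1-t}.$$
Let $E\subset\mathbb R^n\times\mathbb R^n$ be spanned by the first $j$ eigenvectors in the first factor and the first $n+1-j$ in the second. Then $\dim E=n+1$, and for small $z=(u,v)\in E$,
$$\Phi(z)-\Lambda(z)\le a|u|^2+b|v|^2=\kappa^2\|z\|^2 .$$

For $y\in Y$, put
$$\Phi_y(u,v)=\frac{d(G_1u,y)^2}t+\frac{d(y,G_2v)^2}{1-t}.$$
Then $\Phi_y(z)\ge\Phi(z)$. Equality holds when $y$ is the point $m(z)$ at fraction $t$ of the way from $G_1u$ to $G_2v$.

By the CAT(0) inequality, $\Phi_y-\|\cdot\|^2$ is convex. So $\Phi_y-\Lambda$ has a unique minimum point $p(y)$ on $E$, which depends continuously on $y$. The minimum value is nonnegative, so
$$\Phi_y(z)-\Lambda(z)\ge\|z-p(y)\|^2\qquad(z\in E).$$
Taking $y=m(z)$ gives $\|z-p(m(z))\|\le\kappa\|z\|$ on a small closed ball $B\subset E$ about $0$.

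By Brouwer's theorem, every continuous map $B\to E$ close enough to $p\circ m$ has a zero. But $\dim m(B)\le n$, so by (HW) the restriction of $p$ to $m(B)$ can be approximated by maps omitting $0$. This is a contradiction. ∎

For $f\in C(S)$ and $\lambda\ge0$, put
$$L_\lambda f(x)=\int_Se^{\lambda\langle x,z\rangle}f(z)\,dz .$$

**Theorem 4.2.** *Let $F_1,F_2$ be $n$-flats in $X$. Suppose $\alpha,\beta\in C(S)$ satisfy $\alpha(x)+\beta(y)\ge0$ whenever $\hat F_1(x)$ and $\hat F_2(y)$ are antipodal. Then $L_\lambda\alpha$ and $L_\lambda\beta$ satisfy the same condition, for every $\lambda\ge0$. In particular $\int\alpha+\int\beta\ge0$.*

*Proof.* The cones over $\hat F_1$ and $\hat F_2$ are $n$-flats in $CX$. Let $\Phi$ be their squared distance function, as in Lemma 4.1, and put
$$W(u,v)=2|u|^2+2|v|^2-\Phi(u,v)\ \ge\ (|u|-|v|)^2 .$$
Then $W$ vanishes exactly at the points $(rx,ry)$ with $r\geq0$ and $\hat F_1(x)$ antipodal to $\hat F_2(y)$.

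Let $\chi\ge0$ be continuous with compact support in $(0,\infty)$. Put $\alpha_0(u)=\chi(|u|)\alpha(u/|u|)$ and $\alpha_t=e^{t\Delta}\alpha_0$ on $\mathbb R^n$, and define $\beta_t$ likewise. Then $\alpha_0(u)+\beta_0(v)\ge0$ where $W=0$. Given $\varepsilon>0$, compactness gives $k>0$ such that
$$w(t,u,v)=\alpha_t(u)+\beta_t(v)+kW(u,v)+\varepsilon(1+t)$$
is positive at $t=0$.

On bounded time intervals, $w$ is positive outside a compact set. Indeed, $\alpha_t$ and $\beta_t$ are bounded and vanish at infinity, and $W\ge(|u|-|v|)^2$. So if $w$ is not always positive, it has a zero at a first time $t>0$.

At this zero $\partial_tw\le0$, which gives $\Delta\alpha_t+\Delta\beta_t\le-\varepsilon$. But the zero is a spatial minimum. Lemma 4.1, with $f=\alpha_t/k+2|u|^2$ and $h=\beta_t/k+2|v|^2$, gives $\Delta\alpha_t+\Delta\beta_t\ge0$. This contradiction shows that $w>0$.

Letting $\varepsilon\to0$, we get $\alpha_t(u)+\beta_t(v)\ge0$ where $W=0$. Take $|u|=|v|=1$ and let $\chi$ converge to the Dirac mass at $1$. This proves the claim for $\lambda=1/(2t)$, and the case $\lambda=0$ follows by continuity. ∎

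**Corollary 4.3.** *Let $A$ be an invariant set. Let $F\in\mathcal F$ and $F'\in\mathcal F'$ belong to minimal families, possibly the same one. Then*
$$A_{\mathcal F'}=-\bigcup_{x\in A_{\mathcal F}}O_{F'}(\hat F(x)).$$
*For every $r>0$, the open $r$-neighbourhoods of $A_{\mathcal F}$ and $A_{\mathcal F'}$ have equal volume.*

*Proof.* The right-hand side is a compact set $E$, and $E\subset A_{\mathcal F'}$ by Lemma 3.1(a). If $\hat F(x)$ and $\hat F'(y)$ are antipodal, Lemma 2.1(a) gives $d(-y,E)\le d(x,A_{\mathcal F})$. For every continuous nondecreasing $\chi$, Theorem 4.2 therefore gives
$$\int\chi(d(\cdot,A_{\mathcal F}))\ge\int\chi(d(\cdot,E))\ge\int\chi(d(\cdot,A_{\mathcal F'})).$$
Exchanging the two flats shows that equality holds throughout. Both claims follow. ∎

**Corollary 4.4.** *Let $f$ be increasing. Then $L_\lambda f$ is increasing and $\int f(z)\,z\,dz=0$. If there is no balanced set, then the harmonic component of $f$ of degree two also vanishes.*

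*Proof.* Apply Theorem 4.2 to the flats $gF$ and $F$, with $\alpha=f$ and $\beta(y)=-f(-y)$. By (3.1), $L_\lambda f$ is increasing.

Put $s=\int f(z)z\,dz$. Differentiating at $\lambda=0$ shows that $\langle\cdot,s\rangle$ is increasing. If $s\ne0$, the only point below $x=-s/|s|$ is $x$ itself. Then $O_F(g\hat F(x))=\{-x\}$ for all $g\in\Gamma$. By Lemma 2.1(a), $\hat F(x)$ is a fixed point, contrary to hypothesis. So $s=0$.

The next Taylor coefficient, $q(x)=\int\langle x,z\rangle^2f(z)\,dz$, is therefore increasing. It is also even. If $q$ were not constant, its set of minima would be balanced. ∎

If $n=1$, Corollary 4.4 shows that $S$ is a single class, so the action is minimal by Lemma 3.1. **In §§5–8 we assume $n\ge2$.**

## 5. The classes are submanifolds

Call a closed unital subalgebra $\mathcal C\subset C(S)$ *admissible* if it contains the harmonic components of all its elements, and contains no nonzero harmonic of degree one or two. Its *classes* are the joint level sets of its elements. Its *leaves* are the connected components of the classes. By Stone–Weierstrass, $\mathcal C$ consists of all continuous functions that are constant on classes.

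**Lemma 5.1.** *If there is no balanced set, then the classes of $\preceq$ are the classes of an admissible algebra.*

*Proof.* Differences of nonnegative increasing functions form an algebra that separates the classes of $\preceq$. Let $\mathcal C$ be its closure. By Corollary 4.4, $\mathcal C$ is orthogonal to the harmonics of degrees one and two, and it is invariant under all $L_\lambda$. Differentiating at $\lambda=0$, we see that it is invariant under every integral operator whose kernel is a polynomial in $\langle x,z\rangle$. The projections onto harmonics are such operators. ∎

Let $\mathcal C$ be admissible. Consider the algebra generated by all homogeneous polynomials that are constant on its classes. This algebra separates the classes, contains $|x|^2$, and is closed under the Laplacian. So it is a maximal Laplacian algebra in the sense of Mendes and Radeschi. Their results [MR20, Theorems A and D, and §3] give the following.

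**(MR1)** The classes are smooth compact submanifolds, each of pure dimension. They are *equidistant*: the distance to a class is constant on every class. The leaves are also equidistant.

**(MR2)** Let $y,y'$ lie in a class $Y$, and let $\gamma$ be a unit speed great circle starting at $y$ normal to $Y$. Then there is such a circle $\gamma'$ starting at $y'$ with $\gamma(s)$ and $\gamma'(s)$ in the same class for all $s$.

**Proposition 5.2.** *Let $\mathcal C$ be admissible.*

(a) *The convex hull of each class contains $0$ in its interior.*

(b) *Either all classes are finite, or every leaf has positive dimension and meets every hyperplane through $0$.*

(c) *In the second case, if some reflection preserves every class, then $-Z=Z$ for every class $Z$.*

*Proof.* (a) Take probability densities in $\mathcal C$ that concentrate on the given class. A weak limit is a measure on the class with mean $0$ and covariance $I/n$.

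(b) By equidistance, $\{x\}$ is a leaf exactly when $\langle x,\cdot\rangle$ is constant on all leaves. So these points form the unit sphere of a subspace $U$. By (MR1) this sphere is the union of the finite classes. Hence the quadratic form $|\mathrm{pr}_Ux|^2$ belongs to $\mathcal C$, and $U$ is $0$ or $\mathbb R^n$.

Suppose that a leaf $Y$ misses a hyperplane. Then $0\notin\operatorname{conv}Y$, so $x\mapsto\max_{y\in Y}\langle x,y\rangle$ has a unique minimum point on $S$. This function is constant on leaves, so that point is a leaf and $U\ne0$.

(c) Let $r$ be the reflection, $e$ a unit normal of its mirror, and $Y$ the class of $e$. We may assume $Y\neq S$. Negatives of classes are classes, because homogeneous polynomials separate the classes. Hence $Y=rY=-Y$. The isometry $-r$ preserves $Y$, fixes $e$, and acts as $-1$ on $T_eS$. So the second fundamental form of $Y$ vanishes at $e$.

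Put $\delta=d(\cdot,Y)$. By harmonic expansion, the Laplacian of a smooth element of $\mathcal C$ lies in $\mathcal C$. So $\Delta\delta$ is constant on the classes in a punctured tubular neighbourhood of $Y$. Along a normal geodesic with principal curvatures $\kappa_i$,
$$\Delta\delta=(\operatorname{codim}Y-1)\cot s-\sum\kappa_i-s\sum(1+\kappa_i^2)+O(s^2).$$
Comparing with $e$ by (MR2), we find that all $\kappa_i$ vanish everywhere. Thus the leaves of $Y$ are the unit spheres of subspaces $U_1\ni e,U_2,\dots,U_m$.

The reflection $r$ permutes the leaves and, by (b), fixes a point of each. So it preserves each $U_j$, and therefore $e\perp U_j$ for $j\ne1$. It follows that normal geodesics from $e$ do not meet $Y$ at times $0<s<\pi/2$. By (MR2) the same holds at every point of $Y$. Hence the $U_j$ are pairwise orthogonal, and by (a) they span $\mathbb R^n$.

On a normal geodesic from $e$, the reflection $r$ exchanges the times $s$ and $\pi-s$. By (MR2), these two times give points of the same class on every normal geodesic from $Y$. This says that the linear map equal to $-1$ on $U_j$ and $+1$ on $U_j^\perp$ preserves all classes. The product of these maps is $-1$. ∎

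## 6. Branching

For $F\in\mathcal F$ and $\zeta\in\partial X$, put $K=\operatorname{conv}O_F(\zeta)$, so that $K\cap S=O_F(\zeta)$. By Lemma 2.1(a), the convex function $f=b_\zeta\circ F$ satisfies
$$\lim_{t\to\infty}f(tv)/t=\max_{p\in K}\langle p,v\rangle .\tag{6.1}$$

A *limit* of the pair $(F,\zeta)$ is a pair $(F',\zeta')=\lim\,(g_jF(\cdot+y_j),g_j\zeta)$, with $g_j\in\Gamma$ and $y_j\in\mathbb R^n$. Its function is $f'=\lim\,(f(\cdot+y_j)-f(y_j))$, up to a constant. Hence its convex set satisfies $K'\subset K$. Limits of limits are limits.

We call $(F,\zeta)$ a *branching pair with normal space* $N\neq0$ if
$$O_F(\zeta)=S\cap(p+N)\quad\text{for some }p\in N^\perp\text{ with }|p|<1 .$$

**Lemma 6.1.**

(a) *If $O_F(\zeta)$ has more than one point, then some limit of $(F,\zeta)$ is a branching pair.*

(b) *Suppose $O_F(\zeta)$ is the disjoint union of nonempty closed sets $O_1,O_2$. Then some limit has $O_{F'}(\zeta')=\{x_1,x_2\}$ with $x_i\in O_i$.*

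*Proof.* We first show that, for $p$ in the relative boundary of $K$, some limit has $p\in K'$ and $\dim K'<\dim K$.

By (6.1), the function $f-\langle p,\cdot\rangle+\varepsilon|\cdot|$ attains its minimum at some point $y_\varepsilon$. Translating by $y_\varepsilon$ with $\varepsilon\to0$, we get a limit for which $\tilde f=f'-\langle p,\cdot\rangle$ is minimal at $0$. Let $v\neq0$ be an outer normal of $K$ at $p$, parallel to the affine hull of $K$. Then $\tilde f$ is nonincreasing in the direction $v$. A further limit, along $tv$ with $t\to\infty$, makes $\tilde f$ constant in the direction $v$ and leaves it minimal at $0$. By (6.1), this limit has $p\in K'\subset K\cap(p+v^\perp)$, as required.

(a) Take a limit with $\dim K'$ positive and as small as possible. Suppose a relative boundary point $p$ of $K'$ has $|p|<1$. The step above gives a limit of smaller dimension containing $p$. Its convex set is not a point, since its extreme points lie in $S$. This contradicts minimality. So the relative boundary of $K'$ lies in $S$, and $K'$ is an affine section of the unit ball.

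(b) If $\dim K\ge2$, the unit vectors parallel to $K$ form a connected set. For $i=1,2$, those whose exposed face meets $O_i$ form a nonempty closed subset, and the two subsets cover. So some proper face meets both $O_1$ and $O_2$. By induction, $K$ has a one-dimensional face $[x_1,x_2]$ with $x_i\in O_i$. Any limit whose convex set contains the midpoint of this face contains the whole face. Apply the first step repeatedly to the midpoint. ∎

**Lemma 6.2.** *Let $(F,\zeta)$ be a branching pair, and put $L=N^\perp$. There are a flat $G:L\times\mathbb R\to X$ and a limit map $\omega$ such that*
$$\omega\hat F(x_1+x_2)=\hat G(x_1,|x_2|)\qquad(x_1\in L,\ x_2\in N,\ x_1+x_2\in S).$$
*For $x\in O_F(\zeta)$, the point $\omega\hat F(x)$ is antipodal to $\omega\zeta$.*

*Proof.* Put $\rho=\sqrt{1-|p|^2}$. By Lemma 2.1(a),
$$-\cos\angle(\zeta,\hat F(x_1+x_2))=\langle p,x_1\rangle+\rho|x_2| .$$
This is linear on $L$, so $\zeta$ lies in the boundary of the parallel set $L\times Y$ of $F(L)$. The formula shows that $\zeta=(-p,\rho\eta)$ there, where $\eta\in\partial Y$ is antipodal to all of $\hat F(S\cap N)$.

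Let $\gamma$ be a ray in $Y$ to $\eta$, and choose $g_j\in\Gamma$ with $g_j(0,\gamma(j))$ bounded. Put
$$G(y,s)=\lim g_j(y,\gamma(j-s)),\qquad\omega=\lim g_j.$$
The claimed formula is clear on $S\cap L$, and on $S\cap N$ it follows from Lemma 2.2. It then holds on the quarter circles between these spheres, because $\omega$ is 1-Lipschitz. Finally, $\omega\zeta=\hat G(-p,-\rho)$. ∎

**Lemma 6.3.** *If a branching pair has normal space $N=\mathbb Re$, then the reflection $r$ in $e^\perp$ preserves every class.*

*Proof.* Take $|e|=1$ and identify $L\times\mathbb R$ with $\mathbb R^n$, so that the flat $G$ of Lemma 6.2 is an $n$-flat. Passing to a limit of translates of $G$, and composing $\omega$ with the corresponding limit map, we may assume that $G$ lies in a minimal family $\mathcal F'$.

Let $A$ be an invariant set, and put $\phi=d(\cdot,A_{\mathcal F})$ and $\phi'=d(\cdot,A_{\mathcal F'})$. The functions $\inf_{a\in A}\angle(a,\cdot)$ and $\sup_{a\in A}\angle(a,\cdot)$ are not increased by $\omega$. For $\langle x,e\rangle\ge0$, the two formulas of Lemma 3.1(b) therefore give
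$$\phi'(x)\le\min\{\phi(x),\phi(rx)\},\qquad\phi'(-x)\ge\max\{\phi(-x),\phi(-rx)\}.$$
Replace $x$ by $-rx$ in the second inequality. Then both $\phi(x)$ and $\phi(rx)$ lie between $\phi'(x)$ and $\phi'(rx)$, and $\phi'(x)\le\phi'(rx)$. By Corollary 4.4 for $\mathcal F'$,
$$\int_{\langle x,e\rangle\ge0}(\phi'(rx)-\phi'(x))\,\langle x,e\rangle\,dx=0 .$$
Hence $\phi\circ r=\phi$. So $r$ preserves every trace, and therefore every class. ∎

Combining this with Lemma 6.1(b), we obtain the following.

**Corollary 6.4.** *If $O_F(\zeta)$ is the disjoint union of nonempty closed sets $O_1,O_2$, then some reflection preserves every class and maps a point of $O_1$ to a point of $O_2$.* ∎

## 7. Classes of positive dimension

**Proposition 7.1.** *Suppose there is no balanced set and the leaves have positive dimension. Then there is a minimal class $Z$ such that $-Z$ is a down-set.*

*Proof.* **Step 1: choice of a minimal set.** By Ellis' theory [Au88], there is an idempotent $\omega_0\in\mathcal E$ such that $\omega_0\mathcal E\omega_0$ is a group and every point of $\Theta=\omega_0(\partial X)$ lies in a minimal set. Limit maps are 1-Lipschitz, so every $\omega_0\omega$ restricts to a bijective isometry of $\Theta$. Hence every $\omega\in\mathcal E$ is isometric on $\Theta$.

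By repeated use of (2.1), a limit map sends any given finite subset of $\partial X$ into the boundary of an $n$-flat. So every finite subset of $\Theta$ embeds isometrically in $S$, and by compactness so does $\Theta$. As the fixed set of $\omega_0$, the set $\Theta$ is Tits-closed and contains all geodesics of length less than $\pi$ between its points.

Suppose $\Theta$ contains an antipodal pair. Then Lemma 3.1(d), applied in both directions, gives minimal classes $Z,Z'$ with $-Z=Z'$, and we are done.

Otherwise $\Theta$ is a compact convex subset of an open hemisphere. Its circumcenter $\theta$ is fixed by all its isometries. The minimal set $M=\mathcal E\theta$ then satisfies
$$\omega_0(M)=\{\theta\}.\tag{7.1}$$
Put $Z=M_{\mathcal F}$. We show that $Z=-Z$, and we may assume $Z\ne S$.

**Step 2: $Z$ is connected.** A reflection preserving all classes preserves all leaves, by Proposition 5.2(b). So, by Corollary 6.4, for each $a\in M$ the set $-O_F(a)$ lies in a single leaf $j(a)$ of $Z$. By Lemma 2.1(b), $j$ is locally constant on $M$.

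Choose one point $z_i$ in each of the finitely many leaves of $Z$. By (7.1), some $g\in\Gamma$ moves all the $\hat F(z_i)$ into a neighbourhood of $\theta$ on which $j$ is constant. Then $j$ is constant on $g\hat F(Z)$. Corollary 4.3, applied to $gF$ and $F$, shows that $Z$ is a single leaf.

**Step 3: there is a branching pair $(F,\zeta)$ with $F\in\mathcal F$ and $\zeta\in M$.** If not, Lemma 6.1(a) shows that $O_F(a)$ is a single point for every $a\in M$. Then $M=\hat F(Z)$. On this set the cone and Tits topologies agree, so $\omega_0$ is isometric on it. This contradicts (7.1).

**Step 4: $Z$ is invariant under the orthogonal group $O(N)$ of the normal space of this pair.** Take $\omega$ from Lemma 6.2, and put
$$\sigma=\omega\circ\hat F,\qquad h(\xi)=\pi-\sup_{a\in M}\angle(a,\xi).$$
The function $h$ is Tits-continuous, and $h\circ\sigma\ge d(\cdot,-Z)$ by Lemma 3.1(b). Since $\sigma$ is $O(N)$-invariant, it suffices to prove that $h\circ\sigma$ vanishes on $-Z$. Suppose instead that $h(\sigma(x_1))>0$ for some $x_1\in-Z$.

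Fix $x_0=p+\rho e\in O_F(\zeta)\subset-Z$. By Lemma 6.2, $h(\sigma(x_0))=0$. Let $c\ge1$ be the codimension of $Z$ in $S$. Let $D$ be the closed normal $c$-disc of $-Z$ at $x_0$, of small radius $s$. It is perpendicular to the sphere $O_F(\zeta)$, so it lies in $L+\mathbb R_+e$. Hence $\sigma|_D$ is isometric.

The function $h\circ\sigma$ is positive on the normal disc at $x_1$ and on the boundaries of all the normal discs. Slide the disc along a path in $-Z$ from $x_0$ to $x_1$. This shows that $\sigma|_{\partial D}$ extends to a Tits-continuous map
$$\tau:D\to\{h>0\}.$$
We show that this contradicts the dimension bound (K).

Fix $z_0\in Z$. Since $h(\sigma(x_0))=0$ and $M$ is minimal, there are $g_j\in\Gamma$ with $\angle(g_j\hat F(z_0),\sigma(x_0))\to\pi$. Let $T$ be the ultrapower of $(\partial X,\angle)$. The maps $g_j\hat F$ define an isometric embedding $S\to T$, and we identify $Z$ with its image. Then
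$$\angle(z_0,\sigma(x_0))=\pi,\qquad \angle(z,\xi)\le\pi-h(\xi)\quad(z\in Z,\ \xi\in\partial X).$$
Joining the points of $\tau(D)$ to the points of $Z$ by geodesics therefore defines a continuous map on the topological join,
$$m:D*Z\to T.$$

We examine $m$ on the subspace $J=\partial D*Z$, which has dimension $n-1$. For a unit vector $w\in\mathbb R^c=T_{x_0}D$, put $\beta_w=\sigma(\exp_{x_0}sw)$. Then
$$\angle(z,\beta_w)\le\pi-s=\angle(z_0,\beta_w)\qquad(z\in Z).\tag{7.2}$$
Near $z_0$ the space $J$ is a manifold, with coordinates $y=(v,tw)\in T_{z_0}Z\times\mathbb R^c$. Here $m(v,tw)$ is the point at distance $t$ from $\exp^Z_{z_0}v$ on the geodesic to $\beta_w$. We claim that
$$\angle(m(y),m(y'))=|y-y'|+o(r)\qquad\text{for }|y|,|y'|\le r\to0 .\tag{7.3}$$

The points $\beta_w$ lie on geodesics from $z_0$ to $\sigma(x_0)$, and $\sigma|_D$ is isometric. So their directions at $z_0$ form a round $(c-1)$-sphere. By (7.2) and the first variation formula, each such direction makes an angle at most $\pi/2$ with both $v$ and $-v$, for every nonzero $v\in T_{z_0}Z$. These angles therefore equal $\pi/2$. So the tangent cone at $z_0$ contains a flat $T_{z_0}Z\times\mathbb R^c$.

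This flat embeds in every ultralimit of blow-ups of $T$ at $z_0$. By CAT(1) comparison, the geodesics to $\beta_w$ from $\exp^Z_{z_0}v$ and from $z_0$ stay within distance $O(|v|)$. In the blow-up they become asymptotic rays, and so they are the parallel rays $(v,tw)$ and $(0,tw)$ of the flat. This proves (7.3).

Suppose now that a point at distance $t$ from $z\in Z$, on the geodesic to $\beta_w$, lies within $\varepsilon$ of $z_0$. Then (7.2) gives $t\le\varepsilon$, and hence $\angle(z,z_0)\le2\varepsilon$. So all points of $J$ mapped near $z_0$ have comparably small coordinates.

Let $\kappa:J\to S^{n-1}$ be the standard map collapsing the complement of the coordinate ball of radius $r$. It has degree one modulo $2$, since $J$ is an iterated suspension of the closed manifold $Z$. By (7.3) and the preceding paragraph, the oscillation of $\kappa$ on the fibres of $m|_J$ tends to $0$ with $r$. For small $r$, a partition of unity thus gives a continuous map $q:m(J)\to S^{n-1}$ with $q\circ m|_J$ close to $\kappa$, hence homotopic to it.

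By (K) and (HW), $q$ extends to $m(D*Z)$. Since $D*Z$ is contractible, $\kappa$ is null-homotopic. This contradiction completes Step 4.

**Step 5: conclusion.** Choose a reflection $r\in O(N)$. The $r$-invariant functions in the algebra of Lemma 5.1 form an admissible algebra. It contains $d(\cdot,Z)$ by Step 4, so $Z$ is one of its classes. Since $Z$ is infinite, Proposition 5.2(c) gives $Z=-Z$. ∎

## 8. Finite classes

**Proposition 8.1.** *Suppose there is no balanced set and all classes are finite. Then there is a minimal class $Z$ such that $-Z$ is a down-set.*

*Proof.* **Step 1: choice of $Z$.** Let $M_1$ be a minimal set, with trace $Z_1$, and put $R=\max_Sd(\cdot,Z_1)$. By Proposition 5.2(a), $0<R<\pi/2$. By (3.2), the set $\{x:d(-x,Z_1)=R\}$ is a closed down-set. So it contains the trace $Z$ of a minimal set $M$.

For $z\in Z$, put
$$E(z)=\{y\in Z_1:d(-z,y)=R\}.$$
The projections of $E(z)$ to $z^\perp$ positively span $z^\perp$. Otherwise some direction at $-z$ would make an angle at least $\pi/2$ with all directions to $E(z)$. Since $R<\pi/2$, moving in that direction would increase $d(\cdot,Z_1)$.

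By Lemma 3.1(b) and lower semicontinuity, $\angle(a,b)\le\pi-R$ for all $a\in M$ and $b\in M_1$. Define the closed set
$$C(\zeta)=\{b\in M_1:\angle(\zeta,b)\le R\}.$$
It follows that
$$C(\ell^-)\subset\partial P(\ell)\quad\text{for every line }\ell\text{ with }\ell^+\in M .\tag{8.1}$$

Let $\varepsilon$ be the least distance between two points of $Z$. By the volume statement of Corollary 4.3, the trace of $M$ in any minimal family has $|Z|$ points and is $\varepsilon$-separated. We deduce:

> **(∗)** Let $G$ be any $n$-flat with $\hat G(z)\in M$. If $a\in M$ and $\angle(a,\hat G(-z))>\pi-\varepsilon$, then a line joins $\hat G(-z)$ to $a$.

Indeed, there is $x\in O_G(a)$ with $d(x,-z)<\varepsilon$. For any such $x$, pull $G$ along $x$ and pass to a minimal family in the orbit closure of the result. The trace of $M$ in that family contains $z$ and $-x$, so $x=-z$. Now Lemma 2.1(c) applies.

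**Step 2: blocks.** A *block* is a triple $(\ell,C,Q)$ with the following properties.

* $\ell$ is a line with $\ell^+\in M$, and $C$ is a closed subset of $C(\ell^-)$.
* For some $n$-flat $G$ and some $z\in Z$, we have $\hat G(\pm z)=\ell^\pm$ and $\hat G(E(z))\subset C$.
* $Q$ is minimal among the closed convex subsets of $P(\ell)$ whose boundary contains $C\cup\{\ell^\pm\}$.

Given $\ell$ and $C$ with the first two properties, such a $Q$ exists. By (8.1), $P(\ell)$ is a candidate. The distance to any candidate is convex on $G$ and nonincreasing in a positively spanning set of directions, so it is constant on $G$. Thus every candidate contains a flat parallel to $G$. It therefore meets the cross-section through $G(0)$ of the parallel set of $G$, which is compact by (K). So Zorn's lemma applies. In particular blocks exist.

Minimality of $Q$ has the following consequence.

> **(∗∗)** Let $\varphi:Q\to X$ be an isometric embedding. Let $Q'\subset X$ be a closed convex set whose boundary contains $\varphi(C\cup\{\ell^\pm\})$. Then $d(\cdot,Q')$ is constant on $\varphi(Q)$. Hence $\varphi$ followed by the projection to $Q'$ is an isometric embedding with the same boundary map.

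Indeed, every nonempty sublevel set of $d(\cdot,Q')$ in $\varphi(Q)$ is closed and convex, and has $\varphi(C\cup\{\ell^\pm\})$ in its boundary. The last assertion is [BH99, II.2.12].

A *morphism* of blocks is an isometric embedding $Q\to Q'$ that sends $\ell^\pm$ to $\ell'^\pm$ and $C$ into $C'$. We claim that some block is *maximal*, in the sense that every morphism out of it maps $C$ onto $C'$.

First, every sequence of morphisms $Q_1\to Q_2\to\cdots$ maps compatibly into a block. To see this, use $\Gamma$ to keep the images of a base point bounded, and pass to the limit. This gives compatible isometric embeddings of all the $Q_i$ in $X$. Let $Q$ and $C$ be the closures of the unions of the images of the $Q_i$ and the $C_i$. The first two block properties hold because $M$ and $M_1$ are closed and invariant. Any candidate contained in $Q$ has constant distance from each $Q_i$, by (∗∗), and so equals $Q$.

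If no block were maximal, transfinite induction would give a direct system of blocks, indexed by the countable ordinals, in which the sets $C_\alpha$ strictly increase. Every countable subset of the direct limit lies in one $Q_\alpha$. So the limit is a proper CAT(0) space, and its boundary is compact and metrizable. Such a space has no strictly increasing chain of closed sets indexed by all countable ordinals. This proves the claim.

Fix a maximal block $(\ell,C,Q)$ and put $\zeta=\ell^-$.

**Step 3: if $F\in\mathcal F$, $z\in Z$ and $\angle(\zeta,\hat F(z))>\pi-\varepsilon$, then $z$ is an isolated point of $O_F(\zeta)$.**

Put $a=\hat F(z)$. By (∗) there is a line $\gamma$ from $\zeta$ to $a$, and by (8.1) we have $C\subset\partial P(\gamma)$. Write $\tau_t$ for translation along the line factor, both in $P(\ell)$ and in $P(\gamma)$.

We first embed $Q$ in $P(\gamma)$. Choose $g_j\in\Gamma$ with $g_j\ell(-j)$ bounded. Since $\ell^-=\gamma^-$, the maps $g_j\tau_{-j}$ converge to isometric embeddings
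$$\varphi:P(\ell)\to X,\qquad\psi:P(\gamma)\to X.$$
Their boundary maps are restrictions of the same limit map, and $\varphi(\ell^+)=\psi(a)$ by Lemma 2.2. Apply (∗∗) with $Q'=\psi(P(\gamma))$ and compose with $\psi^{-1}$. This gives an isometric embedding $Q\to P(\gamma)$ that fixes $\zeta$ and every point of $C$, and sends $\ell^+$ to $a$.

Next pull $F$ along $z$, using elements $g_j'$ with limit map $\omega$ and limit flat $F'$. Let $\ell'(t)=F'(tz)$. The maps $g'_j\tau_j$ converge to an isometric embedding $P(\gamma)\to P(\ell')$ with boundary map $\omega$. By (∗∗), we obtain a morphism from our block to a block $(\ell',C(\ell'^-),Q'')$, equal to $\omega$ on $C$. Maximality gives
$$\omega(C)=C(\ell'^-)\supset\hat F'(E(z)).$$

Let $y\in E(z)$, and choose $\beta\in C$ with $\omega\beta=\hat F'(y)$. The set $O_F(\beta)\subset-Z_1$ is finite. We show that $-y$ is its unique nearest point to $z$.

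Let $x$ be any nearest point. By Lemma 2.1(c), a line joins $\beta$ to $\hat F(x)$, so the sum of their Busemann functions is bounded below. Hence $b_\beta\circ F-\langle x,\cdot\rangle$ is bounded below. By (6.1), it is also nonincreasing in the direction $z$. Passing to the limit along $z$, we find that $b_{\omega\beta}\circ F'-\langle x,\cdot\rangle$ is bounded below. But $b_{\omega\beta}\circ F'$ equals $-\langle y,\cdot\rangle$ up to a constant. So $x=-y$.

By Lemma 2.1(a), all $z'$ near $z$ therefore satisfy
$$\angle(\zeta,\hat F(z'))\le R+\angle(\beta,\hat F(z'))=R+d(z',y).$$
This holds for each of the finitely many $y\in E(z)$. If $z'\ne z$ is near $z$, positive spanning gives $y\in E(z)$ with $d(z',y)<\pi-R$. So $z'\notin O_F(\zeta)$, which proves Step 3.

**Step 4: conclusion.** Let $\xi\in\Gamma\zeta$ satisfy $\angle(\xi,\hat F(z))>\pi-\varepsilon$ for some $z\in Z$. By Step 3, applied to a translate of $F$, the set $O_F(\xi)\cap Z$ is nonempty, open and closed in $O_F(\xi)$. Since $Z$ is a class, Corollary 6.4 gives
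$$O_F(\xi)\subset Z.\tag{8.2}$$

Now let $z_0\in Z$ and $g\in\Gamma$, and put $\eta=g\hat F(-z_0)$. By Corollary 4.3, applied to $F$ and $gF$, the point $\eta$ is antipodal to $\hat F(z)$ for some $z\in Z$. By Lemma 3.1(d), $\eta$ is a limit of points $\xi\in\Gamma\zeta$. By lower semicontinuity these eventually satisfy (8.2). Lemma 2.1(b) then gives $O_F(\eta)\subset Z$.

As $g$ was arbitrary, (3.1) shows that every point below $-z_0$ lies in $-Z$. ∎

## 9. Proofs of the theorems

**Proof of Theorem D.** The case $n=1$ was settled in §4, so let $n\ge2$. By Proposition 3.2 we may assume that there is no balanced set. Lemma 5.1 and Propositions 5.2(b), 7.1 and 8.1 then give a minimal set $M$, with trace $Z$, such that $-Z$ is a down-set.

The closed down-set $Z\cup-Z$ is not balanced, so it equals $S$. The classes $Z$ and $-Z$ are equal or disjoint, and $S$ is connected. Hence $Z=S$. By Lemma 3.1(c), $M=\partial X$. ∎

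Fixed points at infinity are handled by a standard observation; compare [AB98].

**Lemma 9.1.** *If $\Gamma$ acts geometrically and fixes $\xi\in\partial X$, then $z_jo\to\xi$ for some central elements $z_j\in\Gamma$. If $X$ is also geodesically complete, then $\xi$ lies in the boundary of the Euclidean factor.*

*Proof.* Let $\gamma$ be a ray to $\xi$, and choose $g_j\in\Gamma$ with $g_j^{-1}\gamma(j)$ bounded. Each element $s$ of a finite generating set has bounded displacement along $\gamma$. So, along a subsequence, $g_j^{-1}sg_j$ is independent of $j$ for all $s$. Then $z_j=g_jg_1^{-1}$ is central and $z_jo\to\xi$.

The displacement function of a central element is convex and bounded. If $X$ is geodesically complete, it is constant. The element is then a translation of the Euclidean factor [BH99, II.6.15]. ∎

**Proof of Theorem A.** Suppose first that $\Gamma$ fixes no point of $\partial X$. By Theorem D the action is minimal, so any two points of $\partial X$ are dual. In particular there are $g_j\in\Gamma$ such that $g_jo$ and $g_j^{-1}o$ converge to the two endpoints of a rank one line. Such elements are rank one isometries for large $j$ [Ba95, Lemmas III.3.1 and III.3.2].

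If $\Gamma$ fixes a point at infinity, its center is infinite by Lemma 9.1. The center is finitely generated [BH99, II.7.6], so it contains an axial isometry. The union $\mathbb R\times Y$ of its axes is $\Gamma$-invariant, and so has boundary $\partial X$. Since $\operatorname{diam}\partial_TX>\pi$, the space $Y$ is bounded and $\partial X$ has two points. The axes therefore have rank one. ∎

**Proof of Theorem B.** If $\Gamma$ fixes a point at infinity, then $X$ has a line factor by Lemma 9.1. Otherwise apply Theorems D and S. In alternative 2 the Tits diameter is $\pi$, so the rank is at least two. ∎

**Proof of Theorem C.** Take the de Rham decomposition $X=X_0\times X_1\times\dots\times X_r$, with $X_0$ Euclidean [FL08; Ly26, Theorem D]. It is finite because every nontrivial factor contains a line. Put $G_i=\operatorname{Isom}(X_i)$. By uniqueness of the decomposition, $G=\prod G_i$ has finite index in $\operatorname{Isom}(X)$. So we may assume that $\Gamma$ is a cocompact lattice in $G$.

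*Step 1: every point of $\partial X_i$ lies in a $G_i$-minimal set.* This is clear for $i=0$. For $i\ge1$, the group $G_i$ acts cocompactly, and by Lemma 9.1 it fixes no point of $\partial X_i$. By Theorems D and S, either it acts minimally or $X_i$ is a symmetric space or a Euclidean building of rank at least two.

In the second case $\partial_TX_i$ is a thick spherical building, and the sphere $\hat F(S)$ of §3 is an apartment [KL97, §3]. Each of its walls bounds a third hemisphere, whose center forms a branching pair with $F$. By Lemma 6.3, points of $S$ of the same type lie in the same class.

The type is continuous on $\partial X_i$, and $G_i$ acts on types through a finite group. So if $y\preceq x$, then some $g\hat F(y)$ has the type of $x$. The points of $-O_F(g\hat F(y))$ have this type too, and they lie below $y$. Hence $x\preceq y$. Thus all orbit closures of points of $\hat F(S)$ are minimal, and by Lemma 3.1(c) they cover $\partial X_i$.

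*Step 2: $G$ satisfies the duality condition.* Let $\ell=(\ell_i)$ be a line, and take $o=\ell(0)$. For each nonconstant $\ell_i$, let $V_i$ be a neighbourhood of $\ell_i^+$. Finitely many translates of $V_i$ cover the minimal set containing $\ell_i^+$.

By cocompactness there is thus a constant $R$ with the following property. For every $t$, some $g=(g_i)\in G$ satisfies $d(go,\ell(-t))\le R$ and $g_i^{-1}\ell_i^+\in V_i$ for all these $i$. Shrink the $V_i$ and let $t\to\infty$ with $t/R\to\infty$. This gives a sequence $h_j\in G$ with $h_jo\to\ell^-$ and $h_j^{-1}o\to\ell^+$.

*Step 3: passage to $\Gamma$.* Since $\ell^\pm$ are antipodal, $d(h_j^{-1}o,h_jo)/d(o,h_jo)\to2$. Fix $m\ge1$. After rescaling, the broken path $o,h_jo,\dots,h_j^mo$ converges in an asymptotic cone to a local geodesic, hence to a geodesic. So $h_j^mo\to\ell^-$, and likewise $h_j^{-m}o\to\ell^+$.

Let $U$ be a compact neighbourhood of the identity in $G$. Since $G/\Gamma$ has a finite invariant measure, there is $m_0$ such that for no $j$ are the sets $h_j^mU\Gamma$, $0\le m\le m_0$, pairwise disjoint. Along a subsequence, $h_j^m\in U\Gamma U^{-1}$ for a fixed $m\ge1$. Hence $u^{-1}\ell^-$ and $u'^{-1}\ell^+$ are $\Gamma$-dual for some $u,u'\in U$. Duality is a closed relation, so shrinking $U$ shows that $\ell^-$ and $\ell^+$ are $\Gamma$-dual. ∎
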